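\documentclass[12pt, reqno]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage{hyperref}
\usepackage[parfill]{parskip}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}
\newtheorem*{Theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\numberwithin{theorem}{section}

\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}

\begin{document}
\title[Many-particle Hardy inequalities]{Many-particle Hardy inequalities for antisymmetric and hard-core functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Hardy inequality, antisymmetric functions, sharp constant, equilibrium measure, hard spheres.}
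\subjclass[2020]{26D10, 39B62, 35A23, 81V70.}

\begin{abstract}
We prove that every Hardy inequality on the half-line, discrete or continuous, extends to antisymmetric functions of any number of variables, with the same weight and no loss in the constant. More generally, on the integer lattice of any dimension we characterize the pair weights for which a Hardy inequality holds, for all particle numbers, on functions vanishing when two particles meet. The method also shows that the ground state energy of $N$ hard spheres of diameter $a$ in a container of volume $V$ is at least $4\pi aN^2/V$, at every density and with no error term.
\end{abstract}

\maketitle

\section{Introduction}
The \emph{Hardy inequality} on the half-line is the model for lower bounds on kinetic energy by potential energy. With a general weight $w\geq0$ it takes the form
\begin{equation}\label{1.1}
\int_0^\infty w(r)|f(r)|^2dr\leq\int_0^\infty|f'(r)|^2dr,\qquad f\in C_0^\infty(0,\infty),
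\end{equation}
the classical example being $w(r)=1/(4r^2)$. This paper is about its counterpart for functions of $d$ variables obeying the \emph{antisymmetric condition}
\begin{equation}\label{1.2}
u(\dots,x_j,\dots,x_i,\dots)=-u(\dots,x_i,\dots,x_j,\dots),\qquad i\neq j.
\end{equation}
Such a function describes $d$ fermions on a line. It vanishes on the planes $x_i=x_j$, so \eqref{1.1} applies to each pair of particles. Adding up the pairs, however, spends the kinetic energy of each particle $d-1$ times. For the classical weight this loss is known to be avoidable.

\begin{Theorem}[M. and T. Hoffmann-Ostenhof, Laptev, Tidblom \cite{hhlt}]
Let $d\geq2$ and let $u\in C_0^\infty(\R^d)$ satisfy \eqref{1.2}. Then
\begin{equation}\label{1.3}
\frac12\int_{\R^d}\sum_{i<j}\frac{|u(x)|^2}{|x_i-x_j|^2}\,dx\leq\int_{\R^d}|\nabla u(x)|^2dx,
\end{equation}
and the constant is sharp.
\end{Theorem}

The proof depends on an algebraic identity for the function $1/x$, which is available neither for other weights nor for difference operators. For related inequalities, and for fermions in higher dimensions, where the constant decays with the number of particles, see \cite{lundholm,fhls,schulz}.

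Sharp constants are harder to find on lattices. For $u\in C_c(\Z^d)$, that is, of finite support, put $D_ju(n):=u(n)-u(n-e_j)$ and $Du:=(D_1u,\dots,D_du)$. For the one-point weight $|x|^{-2}$, Hoffmann-Ostenhof and Laptev \cite{hl} found the sharp antisymmetric constant $(d^2-2)^2/4$ on $\R^d$. Gupta \cite{gupta} showed that the constant on $\Z^d$ also has order $d^4$, and drew attention to the lack of exact constants on lattices of dimension above one. Without antisymmetry, the constant for $|n|^{-2}$ has since been shown to equal $(d-2)^2/4$ for $3\leq d\leq8$ and to be smaller for $d\geq9$ \cite{alpay,lizama}, and its asymptotics have been determined \cite{gupta2,huang}. We know of no sharp many-particle Hardy inequality with inverse-square weight on a lattice.

Our first result finds the sharp constant on $\Z^d$ for every pair weight and every $d$. The loss in passing from two particles to many is never necessary.

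\begin{theorem}\label{thm1.1}
Let $w:\N\to[0,\infty)$, put $w(0):=0$, and let $d\geq2$. The inequality
\begin{equation}\label{1.4}
\sum_{n\in\Z^d}\sum_{i\neq j}w(|n_i-n_j|)\,|u(n)|^2\leq\sum_{n\in\Z^d}|Du(n)|^2
\end{equation}
holds for all $u\in C_c(\Z^d)$ satisfying \eqref{1.2} if and only if
\begin{equation}\label{1.5}
\sum_{n\geq1}w(n)|f(n)|^2\leq\sum_{n\geq1}|f(n)-f(n-1)|^2
\end{equation}
holds for all finitely supported $f$ with $f(0)=0$.
\end{theorem}

\begin{remark}
Hardy's series inequality is \eqref{1.5} with $w(n)=1/(4n^2)$. Hence
\begin{equation}\label{1.6}
\frac12\sum_{n\in\Z^d}\sum_{i<j}\frac{|u(n)|^2}{|n_i-n_j|^2}\leq\sum_{n\in\Z^d}|Du(n)|^2,
\end{equation}
and $1/2$ is sharp for every $d\geq2$. One may also take the larger weight $w(n)=2-\sqrt{1+1/n}-\sqrt{1-1/n}$ of Keller, Pinchover and Pogorzelski \cite{kpp}. It cannot be increased at any point in \eqref{1.5}, so the same is true in \eqref{1.4}.

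Inequality \eqref{1.6} contains the growth rate found in \cite{gupta}. Indeed, the numbers $V_i:=\sum_{j\neq i}(n_i-n_j)^{-1}$ satisfy $\sum_iV_i^2=\sum_{i\neq j}(n_i-n_j)^{-2}$ and $\sum_in_iV_i=d(d-1)/2$. By the Cauchy--Schwarz inequality, the weight in \eqref{1.6} is at least $d^2(d-1)^2/(16|n|^2)$.
\end{remark}

The same principle holds in Euclidean space.

\begin{theorem}\label{thm1.3}
Let $w:(0,\infty)\to[0,\infty)$ be measurable and let $d\geq2$. The inequality
\begin{equation}\label{1.7}
\int_{\R^d}\sum_{i\neq j}w(|x_i-x_j|)\,|u(x)|^2dx\leq\int_{\R^d}|\nabla u(x)|^2dx
\end{equation}
holds for all $u\in C_0^\infty(\R^d)$ satisfying \eqref{1.2} if and only if \eqref{1.1} holds.
\end{theorem}

In spectral terms: identical fermions on a line, with a purely attractive pair potential of any shape, have negative energy states only if two of them already do.

The proofs use antisymmetry only through the \emph{hard-core condition}
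\begin{equation}\label{1.8}
u(x_1,\dots,x_d)=0\quad\text{whenever }x_i=x_j\text{ for some }i\neq j.
\end{equation}
With this condition the particles may move in any dimension $k$. Let $X$ be either $\Z^k$ or the discrete torus $\T:=(\Z/L\Z)^k$ with $L\geq3$. For functions on $X^d$, the gradient $D$ acts in all $kd$ coordinates. The inequality of interest is
\begin{equation}\label{1.9}
\sum_{x\in X^d}\sum_{i\neq j}w(x_i-x_j)\,|u(x)|^2\leq\sum_{x\in X^d}|Du(x)|^2.
\end{equation}

\begin{definition}\label{def1.4}
An even function $w:X\to[0,\infty)$ with $w(0)=0$ is a \emph{Hardy weight on $X$} if
\begin{equation}\label{1.10}
\sum_{x\in X}w(x)|f(x)|^2\leq\sum_{x\in X}|Df(x)|^2
\end{equation}
for all $f$ that vanish at the origin and are constant outside a finite set.
\end{definition}

It is enough to test \eqref{1.10} on even $f\geq0$. Replacing $f$ by $\big(\frac12|f(x)|^2+\frac12|f(-x)|^2\big)^{1/2}$ preserves the left side and does not increase the right side.

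\begin{theorem}\label{thm1.5}
Let $w$ be a Hardy weight on $\T$. Then \eqref{1.9} holds for all $d\geq2$ and all $u$ on $\T^d$ satisfying \eqref{1.8}.
\end{theorem}

\begin{theorem}\label{thm1.6}
Let $k\geq1$ and let $w:\Z^k\to[0,\infty)$ be even, with $w(0)=0$. Then \eqref{1.9} holds for all $d\geq2$ and all finitely supported $u$ satisfying \eqref{1.8} if and only if $w$ is a Hardy weight on $\Z^k$.
\end{theorem}

\begin{remark}\label{rem1.7}
For $k\leq2$, a constant at infinity can be removed at arbitrarily small cost by a linear ($k=1$) or logarithmic ($k=2$) cut-off. So \eqref{1.10} need only be tested on finitely supported $f$. In particular, the logarithmic inequalities on $\Z^2$ of \cite{kl,hkp} extend to any number of particles with no loss.

For $k\geq3$ and finitely supported $w$, Definition \ref{def1.4} is the variational form of the requirement that two particles do not bind and have non-negative scattering length. Theorem \ref{thm1.6} shows that this decides whether any number of hard-core lattice bosons can bind. For general potentials in $\R^3$ such a criterion is false \cite{baumgartner}. For $k\geq2$, our sharpness statements concern the class \eqref{1.8}, not the smaller class of antisymmetric functions.
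\end{remark}

\begin{remark}
Let $w\geq0$ be even on $\T$, and let $E_d$ be the minimum of the right side minus the left side of \eqref{1.9} over normalized $u$ satisfying \eqref{1.8}. Suppose that $E_2\geq0$. Testing with $u=f(x_1-x_2)$ shows that $w+E_2/2$, restricted to $x\neq0$, is a Hardy weight. Theorem \ref{thm1.5} then gives
$$E_d\geq\binom d2E_2\qquad\text{for all }2\leq d\leq L^k.$$
Thus the energy of a hard-core lattice gas is at least the sum of its two-particle energies, at every density.
\end{remark}

Our last result is a bound of this kind for hard spheres in $\R^3$.

\begin{theorem}\label{thm1.9}
Let $\Lambda\subset\R^3$ be bounded and open, $a>0$ and $N\geq1$. Let
$$\Omega:=\{x\in\Lambda^N:\ \operatorname{dist}(x_i,\Lambda^c)>a/2,\ \ |x_i-x_j|>a\ \text{ for all }i\neq j\}$$
be the configuration space of $N$ balls of diameter $a$ in $\Lambda$. Then for $u\in C_0^\infty(\Omega)$ we have
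\begin{equation}\label{1.11}
\frac{4\pi aN^2}{|\Lambda|}\int_\Omega|u(x)|^2dx\leq\int_\Omega|\nabla u(x)|^2dx.
\end{equation}
\end{theorem}

\begin{remark}
Let $e(\rho)$ be the ground state energy per particle of the hard-sphere Bose gas at density $\rho$, in the thermodynamic limit. Theorem \ref{thm1.9} gives
$$e(\rho)\geq4\pi a\rho\qquad\text{for every }\rho.$$
Dyson \cite{dyson} proved that $e(\rho)\leq4\pi a\rho(1+o(1))$ as $\rho a^3\to0$, so the constant $4\pi$ in \eqref{1.11} is sharp. His lower bound was smaller by a factor $10\sqrt2$. Lieb and Yngvason \cite{ly} closed this gap by proving $e(\rho)\geq4\pi a\rho(1-C(\rho a^3)^{1/17})$. Fournais and Solovej \cite{fs} obtained the positive Lee--Huang--Yang correction as a lower bound. Their result is stronger than ours for sufficiently small $\rho a^3$. What is new in \eqref{1.11} is that it holds at all densities, for all $N$ and in every container.
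\end{remark}

All the proofs start from the classical \emph{expansion of the square}. If $P$ is smooth and positive on the support of a test function $v$, then
\begin{equation}\label{1.12}
0\leq\int\Big|\nabla v-\frac{\nabla P}{P}\,v\Big|^2=\int|\nabla v|^2-\int\frac{-\Delta P}{P}\,|v|^2.
\end{equation}
The vector fields used for many particles in \cite{hhlt,gupta} come from a product of functions of pairs. For a general weight, such a product generates three-particle terms that have no sign. Instead we follow Dyson \cite{dyson} in freezing all particles but one. For the remaining particle we take $P$ to be the \emph{equilibrium potential} of the frozen ones, with the two-particle ground state as the kernel. This is a linear combination of pair functions, so the resulting weight is a sum over pairs, with coefficients depending on the configuration. Each pair receives one coefficient from each of its two particles. Either may be too small, but their sum is always large enough (Lemma \ref{lem2.2}).

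Equilibrium measures and kernels of negative type are classical \cite{landkof,schoenberg}. For hard spheres $P$ is a torsion function, whose use in \eqref{1.12} is well known \cite{brasco}. The sum rule that we prove for it (Lemma \ref{lem5.2}) is a relative of Kac's formula for return times \cite{kac}.

Section \ref{sec:torus} contains the proof of Theorem \ref{thm1.5}. From it we derive Theorems \ref{thm1.6} and \ref{thm1.1} in Section \ref{sec:lattice}, and Theorem \ref{thm1.3} in Section \ref{sec:euclid}. Section \ref{sec:spheres}, which can be read independently, proves Theorem \ref{thm1.9}.

\section{Many-particle Hardy inequality on the torus}\label{sec:torus}
On $\T$ we write $-\Delta f(x):=\sum_{y\sim x}(f(x)-f(y))$ and $(f*g)(x):=\sum_yf(x-y)g(y)$. In the next two lemmas, $\phi$ is a real even function on $\T$ such that
\begin{equation}\label{2.1}
\phi(0)=0,\qquad\nu(x):=-\Delta\phi(x)>0\quad\text{for }x\neq0.
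\end{equation}

\begin{lemma}\label{lem2.1}
\emph{(i)} The form
$$\langle g,h\rangle:=-\sum_{x,y\in\T}g(x)\phi(x-y)h(y)$$
is an inner product on the space $\mathcal H$ of real functions on $\T$ with zero sum.

\emph{(ii)} For every non-empty $S\subset\T$ there are a probability vector $q_S$, whose support is exactly $S$, and a constant $c_S$, such that
$$P_S:=\phi*q_S-c_S$$
vanishes on $S$ and is strictly positive outside $S$.
\end{lemma}

\begin{proof}
(i) Let $p\neq0$ belong to the dual torus. Since $\nu$ is even and has zero sum,
$$\Big(4\sum_{m=1}^k\sin^2(p_m/2)\Big)\widehat\phi(p)=\widehat\nu(p)=\sum_{x\neq0}\nu(x)\big(\cos(p\cdot x)-1\big)<0.$$
Thus $\widehat\phi(p)<0$, and the claim follows from Parseval's identity.

(ii) Let $q$ maximize $\sum_{x,y}q(x)\phi(x-y)q(y)$ among probability vectors supported in $S$. Call the maximum $c$, let $S'$ be the support of $q$, and put $P:=\phi*q-c$. The first order conditions give $P=0$ on $S'$ and $P\leq0$ on $S$. For $x\notin S'$ we have $-\Delta P(x)=(\nu*q)(x)>0$, so $x$ is not a minimum point of $P$. Hence the minimum of $P$ is zero and is attained only on $S'$. In particular $S'=S$.
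\end{proof}

We fix one such $q_S$ for each $S$. The next lemma is the central step of the paper.

\begin{lemma}\label{lem2.2}
Let $x_1,\dots,x_d\in\T$ be distinct, $d\geq2$. Let $S_i:=\{x_j:j\neq i\}$ and
$$\theta_{ij}:=\frac{q_{S_i}(x_j)}{P_{S_i}(x_i)}.$$
Then for $i\neq j$ we have $\phi(x_i-x_j)>0$ and
\begin{equation}\label{2.2}
\theta_{ij}+\theta_{ji}\geq\frac{2}{\phi(x_i-x_j)}.
\end{equation}
\end{lemma}

\begin{proof}
Let $S:=\{x_1,\dots,x_d\}$ and $q_i:=q_S(x_i)>0$. Define
$$r_i:=\frac{q_S-q_{S_i}}{P_{S_i}(x_i)}\in\mathcal H,$$
which is supported in $S$. Let $h\in\mathcal H$ be supported in $S$. On $S$, the function $P_S$ vanishes everywhere and $P_{S_i}$ vanishes except at $x_i$. Since $h$ has zero sum, the constants $c_S$ and $c_{S_i}$ drop out, and
\begin{equation}\label{2.3}
\langle r_i,h\rangle=\frac{1}{P_{S_i}(x_i)}\sum_{x\in S}\big(P_{S_i}(x)-P_S(x)\big)h(x)=h(x_i).
\end{equation}
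Taking $h=r_i$ and $h=r_j$, and using the symmetry of the inner product, we get
$$\|r_i\|^2=r_i(x_i)=\frac{q_i}{P_{S_i}(x_i)},\qquad\langle r_i,r_j\rangle=r_i(x_j)=\frac{q_j}{P_{S_i}(x_i)}-\theta_{ij}.$$
Therefore $\theta_{ij}=(q_j/q_i)\|r_i\|^2-\langle r_i,r_j\rangle$. With $s:=\sqrt{q_j/q_i}$, the sum of the two coefficients is a square:
$$\theta_{ij}+\theta_{ji}=\|s\,r_i-s^{-1}r_j\|^2.$$
Now let $h:=\delta_{x_i}-\delta_{x_j}$. Then $2\phi(x_i-x_j)=\|h\|^2>0$, and \eqref{2.3} gives
$$\langle s\,r_i-s^{-1}r_j,h\rangle=s+s^{-1}\geq2.$$
The Cauchy--Schwarz inequality yields \eqref{2.2}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1.5}]
Fix $0<\epsilon<1$. Let $\lambda$ be the lowest eigenvalue of $-\Delta-(1-\epsilon)w$ on $\T\setminus\{0\}$, with Dirichlet condition at the origin. By \eqref{1.10} we have $\lambda>0$. The graph $\T\setminus\{0\}$ is connected, so by the Perron--Frobenius theorem $\lambda$ is simple and has an eigenfunction $\phi$ that is positive off the origin. By simplicity $\phi$ is even. It satisfies \eqref{2.1}, and
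\begin{equation}\label{2.4}
\frac{\nu(x)}{\phi(x)}=(1-\epsilon)w(x)+\lambda\geq(1-\epsilon)w(x),\qquad x\neq0.
\end{equation}

Let $v$ be a function on $\T$ vanishing on a non-empty set $S$, and write $P=P_S$. If $x\sim y$ both lie outside $S$, expanding the square $P(x)P(y)|v(x)/P(x)-v(y)/P(y)|^2$ gives
$$|v(x)-v(y)|^2\geq\Big(1-\frac{P(y)}{P(x)}\Big)|v(x)|^2+\Big(1-\frac{P(x)}{P(y)}\Big)|v(y)|^2.$$
If $x\notin S$ and $y\in S$, the left side equals the first term on the right. Summing over all edges, we obtain
\begin{equation}\label{2.5}
\sum_{x\in\T}|Dv(x)|^2\geq\sum_{x\notin S}\frac{-\Delta P_S(x)}{P_S(x)}|v(x)|^2=\sum_{x\notin S}\frac{(\nu*q_S)(x)}{P_S(x)}|v(x)|^2.
\end{equation}

Let $u$ satisfy \eqref{1.8}. Fix $i$ and all the variables $x_j$ with $j\neq i$. As a function of $x_i$, $u$ vanishes on $S_i=\{x_j:j\neq i\}$, so \eqref{2.5} applies. We sum over the frozen variables and over $i$. Only configurations of distinct points contribute, and we find
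$$\sum_{x\in\T^d}|Du(x)|^2\geq\sum_x\sum_{i\neq j}\nu(x_i-x_j)\,\theta_{ij}(x)\,|u(x)|^2.$$
Since $\nu$ is even and positive off the origin, Lemma \ref{lem2.2} and \eqref{2.4} give
$$\sum_{i\neq j}\nu(x_i-x_j)\theta_{ij}\geq2\sum_{i<j}\frac{\nu(x_i-x_j)}{\phi(x_i-x_j)}\geq(1-\epsilon)\sum_{i\neq j}w(x_i-x_j).$$
Letting $\epsilon\to0$ finishes the proof.
\end{proof}

\section{Many-particle Hardy inequality on the integer lattice}\label{sec:lattice}
We first transfer Hardy weights from the lattice to large tori. We identify $\T$ with a cube centred at the origin.

\begin{lemma}\label{lem3.1}
Let $w$ be a finitely supported Hardy weight on $\Z^k$ and let $0<\epsilon<1$. Then $(1-\epsilon)w$ is a Hardy weight on $\T$ for all sufficiently large $L$.
\end{lemma}

\begin{proof}
Let $w$ be supported in $\{|x|_\infty\leq R\}$, where $R\in\N$. Fix $M\in\N$ and let $L>4^{M+2}R$. Let $f$ be an even real function on $\T$ with $f(0)=0$, and put $E:=\sum|Df|^2$. The annuli
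$$\{r\leq|x|_\infty\leq2r\},\qquad r=4^mR,\quad1\leq m\leq M,$$
are disjoint. So the edges inside one of them, say $A$, contribute at most $E/M$ to $E$. Let $c$ be the mean of $f$ on $A$. The Poincar\'e inequality on $A$ gives $\sum_A|f-c|^2\leq Cr^2E/M$, with $C$ depending only on $k$. When $k=1$ the set $A$ has two components, and we use here that $f$ is even.

Let $\chi$ equal $1$ for $|x|_\infty\leq r$, vanish for $|x|_\infty\geq2r$, and be linear in $|x|_\infty$ in between. The function $g:=c+\chi(f-c)$ on $\Z^k$ is admissible in \eqref{1.10} and equals $f$ on the support of $w$. On an edge not contained in $A$, its increment is either that of $f$ or zero. On $A$ we use $|D_j\chi|\leq1/r$. This gives
$$\sum w|f|^2=\sum w|g|^2\leq\sum|Dg|^2\leq(1+C'/M)E,$$
with $C'$ depending only on $k$. Choose $M$ so that $(1-\epsilon)(1+C'/M)\leq1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1.6}]
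Let $w$ be a Hardy weight, and let $u$ be finitely supported and satisfy \eqref{1.8}. Only finitely many values of $w$ occur in \eqref{1.9}, so we may assume that $w$ has finite support. For large $L$, both sides of \eqref{1.9} are unchanged when $u$ is regarded as a function on $\T^d$. Lemma \ref{lem3.1} and Theorem \ref{thm1.5} give \eqref{1.9} with $(1-\epsilon)w$ in place of $w$, and we let $\epsilon\to0$.

Conversely, suppose that \eqref{1.10} fails for some $f$. We may take $f$ even and non-negative, and truncate $w$ to have finite support. After adding a small constant to $f$ off the origin and normalizing, we have $f=1$ and $w=0$ for $|x|_\infty\geq R$, and
$$\eta:=\sum w f^2-\sum|Df|^2>0.$$
Fix a non-zero $\zeta\in C_0^\infty(\R^k)$ with $0\leq\zeta\leq1$. For large $\ell$ put
$$\chi(x):=\zeta(x/\ell),\qquad d:=\lfloor\ell^{k-1/2}\rfloor,\qquad u(x):=\prod_i\chi(x_i)\prod_{i<j}f(x_i-x_j).$$
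Then $u$ satisfies \eqref{1.8}. Below, implied constants are independent of $\ell$. We write $Z:=\sum\chi^2$, which has order $\ell^k$, so that $d/Z\to0$.

For distinct points $Y=(x_2,\dots,x_d)$ define $v_Y(x):=\chi(x)\prod_{j\geq2}f(x-x_j)$ and
$$Z(Y):=\sum_xv_Y(x)^2,\qquad Q(Y):=\sum_x\Big(|Dv_Y(x)|^2-\sum_{j\geq2}w(x-x_j)v_Y(x)^2\Big).$$
Let $\mathbb E$ denote expectation for the probability measure proportional to $u^2$. By the symmetry of $u$, the right side minus the left side of \eqref{1.9} equals
\begin{equation}\label{3.1}
d\;\mathbb E\big[Q(Y)/Z(Y)\big]\sum_xu(x)^2.
\end{equation}

Since the points of $Y$ are distinct, $v_Y$ is uniformly bounded. It equals $\chi$ outside the cubes $\{|x-x_j|_\infty<R\}$. Hence $Z(Y)=Z+O(d)$. Call $x_j$ crowded if another point of $Y$ is within sup-distance $2R$ of it, and let $b(Y)$ be the number of crowded points. The cube $\{|x-x_j|_\infty\leq R\}$ contributes $-\eta\chi(x_j)^2+O(1/\ell)$ to $Q(Y)$ if $x_j$ is not crowded, and $O(1)$ otherwise. The edges contained in none of these cubes contribute $O(\ell^{k-2})$. Therefore
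\begin{equation}\label{3.2}
Q(Y)=-\eta\sum_{j\geq2}\chi(x_j)^2+O(b(Y))+o(d).
\end{equation}
The conditional law of $x_1$ given $Y$ is $v_Y^2/Z(Y)$. It gives mass $O(d/Z)$ to the set of points within distance $2R$ of $Y$. By symmetry, it follows that $\mathbb E\,b(Y)=o(d)$ and
$$\mathbb E\,\chi(x_j)^2=Z^{-1}\sum\chi^4+o(1)\longrightarrow\kappa:=\int\zeta^4\Big/\int\zeta^2>0.$$
By \eqref{3.2}, $\mathbb E[Q(Y)/Z(Y)]=(d/Z)(-\eta\kappa+o(1))$. So \eqref{3.1} is negative for large $\ell$, and \eqref{1.9} fails.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1.1}]
Assume \eqref{1.5}. By a linear cut-off, as in Remark \ref{rem1.7}, $w(|\cdot|)$ is a Hardy weight on $\Z$. Condition \eqref{1.2} implies \eqref{1.8}, so \eqref{1.4} follows from Theorem \ref{thm1.6} with $k=1$.

Conversely, assume \eqref{1.4} for one value of $d$. Let $f$ be finitely supported and vanish for $n\leq0$. Take a non-zero real $\zeta\in C_0^\infty(-1,1)$, put $\chi(n):=\zeta(n/\ell)$, and define
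\begin{equation}\label{3.3}
v(n):=f(n_2-n_1)\,\chi(n_1)\prod_{j=3}^d\chi(n_j-3j\ell).
\end{equation}
For large $\ell$, $v$ is supported in the chamber $\{n_1<\dots<n_d\}$. No edge of $\Z^d$ joins two different open chambers. Hence antisymmetrizing $v$ multiplies both sides of \eqref{1.4} by $d!$, and \eqref{1.4} holds for $v$ itself. Divide it by $(\sum\chi^2)^{d-1}$. The left side is at least $2\sum w|f|^2$, and the right side is $2\sum|Df|^2+O(1/\ell)$. Letting $\ell\to\infty$ gives \eqref{1.5}.
\end{proof}

\section{Many-particle Hardy inequality on $\R^d$}\label{sec:euclid}
We obtain the Euclidean inequality as a limit of lattice inequalities, using the following discretization of the weight.

\begin{lemma}\label{lem4.1}
Let $w\geq0$ be integrable and satisfy \eqref{1.1}. For $h>0$ the weight
$$w_h(n):=\frac{h}{\big(1+\sqrt{h\|w\|_1}\big)^2}\int_{(n-1)h}^{nh}w(r)\,dr$$
satisfies \eqref{1.5}.
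\end{lemma}

\begin{proof}
Let $f$ be as in \eqref{1.5}, and let $F$ be the piecewise linear function with $F(nh)=f(n)$. Put $E:=\int|F'|^2=h^{-1}\sum|Df|^2$. By approximation, \eqref{1.1} holds for $F$. For $(n-1)h\leq r\leq nh$ we have $|f(n)-F(r)|\leq\sqrt{hE}$. The triangle inequality in $L^2(w\,dr)$ now gives
$$\Big(\sum_{n\geq1}|f(n)|^2\int_{(n-1)h}^{nh}w\Big)^{1/2}\leq\sqrt E+\sqrt{hE\|w\|_1},$$
which is the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1.3}]
Assume \eqref{1.1}. By monotone convergence we may suppose that $w$ is bounded and has bounded support. Apply Theorem \ref{thm1.1} to the weight $w_h$ and the function $n\mapsto u(hn)$, and multiply by $h^{d-2}$. As $h\to0$, the right side tends to $\int|\nabla u|^2$. Up to a factor tending to one, the term with indices $i,j$ on the left side is
$$\sum_{m\geq1}\int_{(m-1)h}^{mh}w(r)\,dr\ \ h^{d-1}\!\!\sum_{|n_i-n_j|=m}|u(hn)|^2.$$
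The last factor is a Riemann sum for
$$I(r):=\sum_\pm\int_{\R^{d-1}}|u|^2\big|_{x_j=x_i\pm r}\prod_{l\neq j}dx_l$$
at $r=mh$. Since $u\in C_0^\infty(\R^d)$, it differs from $I(r)$ by $O(h)$, uniformly for $r\in[(m-1)h,mh]$. The term therefore converges to $\int_0^\infty wI\,dr=\int w(|x_i-x_j|)|u|^2dx$, and \eqref{1.7} follows.

For the converse, take $f\in C_0^\infty(0,\infty)$, antisymmetrize the function \eqref{3.3} of $d$ real variables, and let $\ell\to\infty$ as before.
\end{proof}

\section{Hardy inequality for hard spheres}\label{sec:spheres}
In this section $U\subset\R^3$ denotes a bounded open set whose complement is a union of closed balls of positive radius. Such a set satisfies the exterior cone condition, so it is regular for the Dirichlet problem. Let $G_U$ be its Green function, extended by zero, and let
$$\tau_U(x):=\int_UG_U(x,y)\,dy$$
be its torsion function. Then $\tau_U>0$ and $-\Delta\tau_U=1$ in $U$, and $\tau_U=0$ on $\partial U$. Also, $G_U(x,\cdot)$ is continuous on $\R^3\setminus\{x\}$.

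\begin{lemma}\label{lem5.1}
For distinct $x,y\in U$ we have
\begin{equation}\label{5.1}
4\pi G_U(x,y)\leq\frac1{|x-y|}-\frac1{\sqrt{|x-y|^2+6\tau_U(x)}}.
\end{equation}
\end{lemma}

\begin{proof}
Let $\omega_x$ be the harmonic measure of $U$ at $x$. Then
$$4\pi G_U(x,y)=\frac1{|x-y|}-\int_{\partial U}\frac{d\omega_x(z)}{|z-y|}.$$
The function $x\mapsto|x-y|^2+6\tau_U(x)$ is harmonic in $U$, with boundary values $|z-y|^2$. Hence it equals $\int|z-y|^2d\omega_x(z)$. Now apply Jensen's inequality to the convex function $t\mapsto t^{-1/2}$.
\end{proof}

By scaling we take $a=1$ from now on. Fix a configuration $x\in\Omega$. Let $B_i$ be the open unit ball centred at $x_i$, and put
$$\Lambda_0:=\{y:\operatorname{dist}(y,\Lambda^c)>1/2\},\qquad U_i:=\Lambda_0\setminus\bigcup_{j\neq i}\overline{B_j},\qquad t_i:=\tau_{U_i}(x_i).$$
The set $U_i$ is the region available to the $i$-th centre. It contains $x_i$ and depends only on the other centres.

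\begin{lemma}\label{lem5.2}
For every $x\in\Omega$ we have $4\pi\sum_{i=1}^Nt_i\leq|\Lambda|$.
\end{lemma}

\begin{proof}
We assign to each particle a share of the volume of $\Lambda$, and show that this share is at least $4\pi t_i$. Put
$$U:=\Lambda_0\setminus\bigcup_j\overline{B_j},\qquad E_i:=U_i\cap\overline{B_i},\qquad\sigma_i:=6t_i,\qquad\theta_i:=1-(1+\sigma_i)^{-1/2}.$$
Then $U_i$ is the disjoint union of $U$ and $E_i$. Define
$$h_i(y):=\frac{4\pi}{\theta_i}\,G_{U_i}(x_i,y),\qquad\mu_i:=\int_Uh_i(y)\,dy.$$
Each $h_i$ is harmonic in $U$ and continuous on $\overline U$. Suppose that $y\in\partial U$ and $h_i(y)>0$. Then $y\in U_i$, so $|y-x_i|=1$ and $|y-x_j|>1$ for $j\neq i$. This can happen for at most one $i$, and then $h_i(y)\leq1$ by \eqref{5.1}. The maximum principle gives $\sum_ih_i\leq1$ in $U$, and so $\sum_i\mu_i\leq|U|$.

The open sets
$$V_i:=\{y\in\Lambda\cap B_i:\ |y-x_i|<|y-x_j|\text{ for all }j\neq i\}$$
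are disjoint subsets of $\Lambda\setminus U$, and $E_i\subset V_i$ up to a null set. It therefore suffices to prove that
\begin{equation}\label{5.2}
4\pi t_i\leq\mu_i+|V_i|.
\end{equation}
Write $r:=|y-x_i|$. Splitting the integral that defines $t_i$ and using \eqref{5.1}, we obtain
\begin{equation}\label{5.3}
4\pi t_i\leq\theta_i\mu_i+\int_{E_i}\Big(\frac1r-\frac1{\sqrt{r^2+\sigma_i}}\Big)dy.
\end{equation}

\emph{Case 1: $\sigma_i\geq3$.} For $r\leq1$ the integrand in \eqref{5.3} is at most $\theta_i+(1/r-1)$. Since $\int_{B_i}(1/r-1)\,dy=2\pi/3$ and $4\pi t_i=2\pi\sigma_i/3$, we get
$$\frac{2\pi}3(\sigma_i-1)\leq\theta_i\big(\mu_i+|V_i|\big).$$
We have $\sigma_i\geq\sqrt{1+\sigma_i}$, which is equivalent to $\sigma_i-1\geq\theta_i\sigma_i$. Dividing by $\theta_i$ gives \eqref{5.2}.

\emph{Case 2: $\sigma_i<3$.} Now the integrand in \eqref{5.3} is at most $1/r-1/2$. As $\theta_i<1$, it is enough to show that
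\begin{equation}\label{5.4}
\int_{E_i}\Big(\frac1r-\frac12\Big)dy\leq|V_i|.
\end{equation}
We compare the two sides along each ray from $x_i$. For a unit vector $e$, let $b$ be the smallest $r>0$ with $x_i+re\notin V_i$. Since $x\in\Omega$, we have $1/2\leq b\leq1$.

We claim that the points of $E_i$ on this ray satisfy $r\leq2b-1$. This is clear if $b=1$. If $b<1$, the point $z:=x_i+be$ either lies outside $\Lambda$ or satisfies $|z-x_j|\leq b$ for some $j\neq i$. In the first case, the closed ball of radius $1-b\leq1/2$ about $z$ misses $\Lambda_0$. In the second case, that ball is contained in $\overline{B_j}$. Either way it misses $U_i$. It contains all points of the ray with $2b-1\leq r\leq1$, which proves the claim.

Put $t:=2b-1$. In polar coordinates, the ray contributes at least $b^3/3=(1+t)^3/24$ to the right side of \eqref{5.4}. It contributes at most $\int_0^t(r-r^2/2)\,dr$ to the left side. Finally,
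$$\frac{(1+t)^3}{24}-\Big(\frac{t^2}2-\frac{t^3}6\Big)=\frac{(1-t)^2(1+5t)}{24}\geq0.$$
Integrating over $e$ gives \eqref{5.4}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1.9}]
With the other centres frozen, $u$ is a smooth function of $x_i$ with compact support in $U_i$. Apply \eqref{1.12} with $P=\tau_{U_i}$, integrate over the other centres and sum over $i$. This gives the many-particle Hardy inequality
$$\int_\Omega|\nabla u(x)|^2dx\geq\int_\Omega\sum_{i=1}^N\frac1{t_i(x)}\,|u(x)|^2dx.$$
By the Cauchy--Schwarz inequality and Lemma \ref{lem5.2}, at every point of $\Omega$ we have
$$\sum_{i=1}^N\frac1{t_i}\geq\frac{N^2}{\sum_it_i}\geq\frac{4\pi N^2}{|\Lambda|}.$$
This is \eqref{1.11} for $a=1$, and the general case follows by scaling.
\end{proof}

\end{document}
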